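\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,geometry,enumitem,hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\newcommand{\sJ}{\mathsf J}
\newcommand{\sN}{\mathsf N}
\newcommand{\sR}{\mathsf R}
\newcommand{\sL}{\mathsf L}
\newcommand{\step}[1]{\par\medskip\noindent\textit{#1}\par}

\newtheorem{MainTheorem}{Theorem}
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Theorem}[Proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{Definition}[Proposition]{Definition}
\newtheorem{Remark}[Proposition]{Remark}

\begin{document}

\title[Cantori of Positive Dimension]{Aubry--Mather Cantor Sets of Positive Hausdorff Dimension for Analytic Twist Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
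\subjclass[2020]{Primary 37E40; Secondary 37J51, 37C45, 37E20}
\keywords{Twist Maps, Aubry--Mather Sets, Hausdorff Dimension, Renormalization}

\begin{abstract}
We study the size of Aubry--Mather Cantor sets of real-analytic
area-preserving twist maps. A question of Sinai and Herman asks
whether the union of these sets has Hausdorff dimension zero.
A $C^\infty$ counterexample was found recently, by a construction
that cannot be analytic. We show that the answer is negative for
analytic maps as well. There is a standard-like map, whose potential
is a trigonometric polynomial of degree at most four, with an
Aubry--Mather Cantor set of rotation number $1/\sqrt2$ and positive
Hausdorff dimension. On this set the semiconjugacy to the rotation is
H\"older continuous and the derivatives of the iterates grow at most
polynomially. Every real-analytic potential acquires such a set after
a change of its first four harmonics. The proof is a renormalization
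with seven parameters and requires no computer assistance.
\end{abstract}

\maketitle
{\footnotesize\tableofcontents}

\section{Introduction and main results}

We consider the exact area-preserving twist maps
\begin{equation}\label{eq:map}
 F_V(x,y)=\bigl(x+y+V'(x),\,y+V'(x)\bigr),\qquad (x,y)\in\T\times\R,
\end{equation}
where $\T=\R/\Z$ and the potential $V:\T\to\R$ is real analytic.
Their orbits correspond to the stationary configurations of the
Frenkel--Kontorova action
\begin{equation}\label{eq:action}
 \sum_{j}\Bigl(\tfrac12(x_{j+1}-x_j)^2+V(x_j)\Bigr).
\end{equation}
For each irrational $\omega$, the recurrent minimizing orbits with
rotation number $\omega$ form a compact invariant set $\M_\omega$,
constructed by Aubry and Le Daeron~\cite{ALD83} and by
Mather~\cite{Mat82}. It is either an invariant circle or a Cantor set,
and in the second case it is called a \emph{cantorus}. Our question
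is whether a cantorus can have positive Hausdorff dimension.

Li and Bak~\cite{LB86} observed numerically that cantori of the
standard map have dimension zero. MacKay~\cite{Mac87} proved this for
every uniformly hyperbolic cantorus, and Fathi~\cite{Fat89} proved
that the union of all the hyperbolic ones has dimension zero.
Hyperbolicity holds for the standard map at large parameter
\cite{Gor85}, and for an open and dense set of rotation numbers of a
generic twist map~\cite{LeC88}. Sinai asked about the dimension of the
union when the nonhyperbolic cantori are included; see
\cite[p.~250]{Fat89}. Herman asked whether this dimension is zero for
every area-preserving twist map of class $C^r$, $r\ge3$
\cite[Problem~3.1.4]{MY02}, having found a counterexample in lower
regularity.

\subsection{Cantori of positive dimension}

Wang~\cite[Theorem~8]{Wan26} recently answered Herman's question in
the $C^\infty$ class, with a map of the form \eqref{eq:map} whose
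cantorus has a projection of positive length. That construction
starts from an invariant circle with wandering intervals and uses
cutoff functions. The second derivative of its potential takes only
finitely many values on a Cantor set, which is impossible for a
nonconstant analytic periodic function. To our knowledge, no analytic
twist map with a cantorus of positive dimension was known. Our first
result shows that four harmonics are enough.

\begin{MainTheorem}[A cantorus of positive dimension]\label{thm:A}
There is a real trigonometric polynomial $V$ of degree at most four
such that the Aubry--Mather set of $F_V$ with rotation number
$1/\sqrt2$ is a Cantor set of positive Hausdorff dimension.
\end{MainTheorem}

Thus Herman's question has a negative answer for real-analytic twist
maps of the cylinder, and even for entire ones. The example is far
from the breakdown of an invariant circle. Its potential has a single
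deep well with a very flat bottom, and the map has no essential
invariant circle at all; see Remark~\ref{rem:final}.

\subsection{Finite codimension and renormalization}

Theorem~\ref{thm:A} is the case $W=0$ of the next statement. It shows
that the phenomenon has finite codimension, in the sense that it
occurs in every translate of a fixed eight-dimensional space of
potentials.

\begin{MainTheorem}[Adjusting four harmonics]\label{thm:B}
Let $\omega=1/\sqrt2$, and let $W:\T\to\R$ be real analytic. There is
a real trigonometric polynomial $U$ of degree at most four such that,
for $V=W+U$, the set $\M_\omega$ of $F_V$ is a cantorus with the
following properties.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2em]
\item The semiconjugacy $\vartheta:\M_\omega\to\T$ to the rotation by
$\omega$ is H\"older continuous with some exponent $\gamma>0$. In
particular, $\dim_H\M_\omega\ge\gamma$.
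\item There is $C>0$ such that $\|DF_V^j(z)\|\le C(1+|j|)^C$ for all
$z\in\M_\omega$ and $j\in\Z$.
\end{enumerate}
\end{MainTheorem}

When the well is deep, a minimizing configuration is a chain of
weakly coupled sites whose bonds follow a Sturmian word in two
letters. We arrange that one type of site lies near a zero of order
seven of the force. We then eliminate sites and rescale, and obtain a
chain of the same form. There are two ways of doing so. In the first,
we eliminate the nondegenerate sites and keep the zero of order seven.
This multiplies the logarithm of the rescaled coupling by about
$1.25$. In the second, we split the zero into one of order five and one
of order three, place them at adjacent sites, and let the bond between
these sites fuse them into a new zero of order seven. This multiplies
the logarithm by about $0.76$. Both steps reproduce a full unfolding
of the zero, so no parameter is lost. By choosing between them we keep
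the rescaled coupling small and bounded away from zero at all levels.
Smallness allows the construction to continue, and the lower bound
gives Theorem~\ref{thm:B}.

Several ingredients have precedents. Renormalization of pairs of
generating functions goes back to MacKay~\cite{Mac93}, and deep wells
are the setting of the anti-integrable limit of Aubry and
Abramovici~\cite{AA90}. Combining two degeneracies into one of higher
order is the mechanism used by Gonchenko, Turaev, and
Shilnikov~\cite{GTS07} for homoclinic tangencies. In dimension one,
Graczyk, Jonker, \'Swi\k{a}tek, Tangerman, and Veerman~\cite{GJSTV}
showed that a large critical exponent forces positive dimension for
circle maps with a flat interval and rotation number of bounded type.
The proofs below use only the classical description of $\M_\omega$
recalled in Section~\ref{sec:AM}.

\medskip
\noindent\textbf{Organization of the paper.}
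Section~\ref{sec:setting} introduces words, chains, and normal
families. Section~\ref{sec:renorm} constructs the two renormalization
steps. In Section~\ref{sec:potential} we iterate them and select the
potential. Section~\ref{sec:geometry} deduces Theorems~\ref{thm:A}
and~\ref{thm:B}.

\section{Setting, notation and definitions}\label{sec:setting}

From now on $\omega=1/\sqrt2$ and
$\tau:=\omega/(1-\omega)=1+\sqrt2$. All holomorphic functions are
real at real points. For $c=(c_0,\dots,c_6)\in\mathbb C^7$ we put
\[
 P_c(x):=x^7+\sum_{i=0}^6c_ix^i.
\]

\subsection{Minimizing configurations}\label{sec:AM}

A sequence $(x_j)_{j\in\Z}$ is \emph{minimizing} if no change of
finitely many terms lowers \eqref{eq:action}. We use the following
facts from \cite{ALD83,Mat82,Ban88}. There is a strictly increasing
function $\chi:\R\to\R$, with $\chi(\theta+1)=\chi(\theta)+1$, such
that the recurrent minimizing configurations with rotation number
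$\omega$ are exactly the sequences of one-sided limits
\begin{equation}\label{eq:hull}
 x_j=\chi(\theta+j\omega+0)\qquad\text{and}\qquad
 x_j=\chi(\theta+j\omega-0),\qquad\theta\in\R.
\end{equation}
The corresponding points $(x_0,x_0-x_{-1})\in\T\times\R$ form
$\M_\omega$. This set is a Cantor set unless it projects onto $\T$.
The phase $\theta$ defines a continuous surjection
$\vartheta:\M_\omega\to\T$ with $\vartheta\circ F_V=\vartheta+\omega$.
Note that \eqref{eq:hull} gives $0\le x_{j+1}-x_j\le1$.

\subsection{Silver words}

In a word $s\in\{A,B\}^\Z$, we regard $s_j$ as the label of the
\emph{bond} between the \emph{sites} $j$ and $j+1$. The \emph{type} of
the site $j$ is $s_{j-1}s_j$. For $\sigma>0$, call $s$
\emph{$\sigma$-balanced} if the numbers of letters in every finite
factor satisfy $|\#A-\sigma\,\#B|\le1+\sigma$. A \emph{silver word} is
a $\tau$-balanced word. The reverse of a silver word is silver.

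\begin{Lemma}\label{lem:words}
A silver word has no site of type $BB$. Cutting it at the sites of
type $AA$ divides it into the blocks $A'=ABA$ and $B'=A$, and the
resulting word in $A',B'$ is silver.
\end{Lemma}

\begin{proof}
A word is $\sigma$-balanced if and only if there are heights
$z_j\in[0,1+\sigma]$ that increase by $1$ across each $A$ and decrease
by $\sigma$ across each $B$. Let $\sigma>1$. Then $BB$ cannot occur, so
we can replace each factor $AB$ by $B$. Every remaining height precedes
a letter $A$ of the original word, and hence lies in $[0,\sigma]$. The
new word is therefore $(\sigma-1)$-balanced. By reversal, the same
holds for the replacement of $BA$ by $B$. Apply the first replacement
with $\sigma=\tau$ and the second with $\sigma=\tau-1$. Since
$\tau-2=1/\tau$, exchanging the two letters gives a silver word.
\end{proof}

We call this new word the \emph{first derived word}, and the cuts the
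\emph{retained sites}. Applying the lemma twice gives the \emph{second
derived word}, with blocks
\begin{equation}\label{eq:second}
 A''=ABAAABA,\qquad B''=ABA.
\end{equation}
Its retained sites are the middle sites of the factors $BAAB$.

\subsection{Chains and normal families}

The \emph{coupling} of a function $h(x,y)$ is
$\sJ[h]:=-\partial_1\partial_2h$.

\begin{Definition}[Chain]
A \emph{chain} is a pair $h=(h_A,h_B)$ of holomorphic functions on a
bidisc $|x|,|y|<r$. A \emph{solution} consists of a silver word $s$
and a sequence $x_j\in(-r,r)$ such that
\begin{equation}\label{eq:chain}
 \partial_2h_{s_{j-1}}(x_{j-1},x_j)+\partial_1h_{s_j}(x_j,x_{j+1})=0
 \qquad(j\in\Z).
\end{equation}
\end{Definition}

Write $\sJ_S=\sJ[h_S]$ and
$f_{ST}(x):=\partial_2h_S(0,x)+\partial_1h_T(x,0)$. At a site of type
$ST$, equation \eqref{eq:chain} reads
\begin{equation}\label{eq:force}
 f_{ST}(x_j)=\int_0^{x_{j-1}}\sJ_S(t,x_j)\,dt
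            +\int_0^{x_{j+1}}\sJ_T(x_j,t)\,dt.
\end{equation}

A \emph{centered family} is a chain depending holomorphically on $c$
in a polydisc about $0\in\mathbb C^7$, such that
$f_{AA}(x)=\sum_{i\le6}c_ix^i+O(x^7)$. We describe it by the five
holomorphic functions
\begin{equation}\label{eq:five}
 \sN:=\frac{f_{AA}-\sum_{i\le6}c_ix^i}{x^7},\quad \sJ_A,\quad \sJ_B,
 \quad \sR:=f_{AA}-f_{AB},\quad \sL:=f_{BA}-f_{AA}.
\end{equation}

\begin{Definition}[Normal family]\label{def:normal}
Let $0<\varepsilon<1/10$. Given $a,b\in\R$ and $d\ge0$, set
\[
 J=e^{-a},\qquad \kappa=e^{-b},\qquad D=e^{d},\qquad K=\kappa D^6.
\]
A centered family is \emph{$\varepsilon$-normal with data $(a,b,d)$}
if it is defined for $|x|,|y|<10D$ and $|c_i|<5$, and the ratios of the
functions \eqref{eq:five} to $1,\,J,\,K,\,1,\,D^7$, respectively,
differ from $1$ by at most $\varepsilon$ on this domain.
\end{Definition}

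\subsection{Elimination and rescaling}

We use the implicit function theorem in the following form. Let
$\Theta(z,t)$ be holomorphic near a real zero $(z_0,t_0)$ at which
$\partial_z\Theta$ is invertible. There are fixed polydiscs about $z_0$
and $t_0$ such that every holomorphic map sufficiently close to
$\Theta$ has exactly one zero $z(t)$ in the first for each $t$ in the
second. This zero is holomorphic in $t$, real for real $t$, and
uniformly close to the zero of $\Theta$. The statement is uniform over
compact families of models $\Theta$.

Suppose that $H=h_0(x,z_1)+h_1(z_1,z_2)+\dots+h_n(z_n,y)$ has a
nondegenerate critical point $z=z(x,y)$. Its critical value $h(x,y)$
satisfies
\begin{equation}\label{eq:elim}
 \partial_1h=\partial_1h_0(x,z_1),\qquad
 \partial_2h=\partial_2h_n(z_n,y),\qquad
 \sJ[h]=\frac{\sJ[h_0]\cdots\sJ[h_n]}{\det\partial_z^2H}.
\end{equation}
The last identity is Cramer's rule for a tridiagonal matrix. By the
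first two, if the interior sites of a block of a stationary sequence
equal $z(x,y)$, then replacing the block by the single bond $h$ leaves
the other sites stationary.

\begin{Lemma}[Rescaling]\label{lem:zoom}
Given $r_0>0$ and $0<\varepsilon<1/10$, there is $M_0>0$ with the
following property. Consider a centered family on
$|x|,|y|,|c_i|<r_0$. Suppose that the ratios of the functions
\eqref{eq:five} to real constants $N,J_A,J_B,R,L$ differ from $1$ by at
most $1/10$, where $1\le N\le12$, $J_A,J_B>0$, and $RL>0$. Put
$m=\min(|R|,|L|)$ and $M=\max(|R|,|L|)$, and assume
\[
 M\le M_0,\qquad J_A,J_B\le M_0\,m^{6/7}.
\]
Then a rescaling of the sites by a factor $r$ with
$|r|\asymp m^{1/7}$, a rescaling of $h$ and of the parameters, and
possibly a reversal of the order of the sites, give an
$\varepsilon$-normal family with
\begin{equation}\label{eq:newdata}
 e^{-a}\asymp J_A\,m^{-6/7},\qquad e^{-b}\asymp J_B\,M^{-6/7},
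 \qquad e^{7d}\asymp M/m.
\end{equation}
Its parameters correspond to old parameters of size $O(M^{1/7})$. For
each real one, every solution of the old chain becomes a solution of
the new chain with $|x_j|\le8D$. All implied constants are absolute.
\end{Lemma}

\begin{proof}
Replace the five constants by the values of the five functions at the
origin. The ratios then differ from $1$ by at most $2/9$. The
substitution $h_S(-x,-y)$ changes $(R,L)$ into $(-R,-L)$, and the
reversal $h_S(y,x)$ changes it into $(-L,-R)$. We may thus assume
$0<R\le L$. Put $r=(R/N)^{1/7}$ and $D=(L/R)^{1/7}$. Replace $h_S(x,y)$
by $h_S(rx,ry)/(rR)$, and use $c_ir^i/R$ as the new parameters. The
family is again centered, and its five constants are
$1,\ rJ_A/R,\ rJ_B/R,\ 1,\ D^7$. This gives \eqref{eq:newdata}.

In the old variables, the domain of Definition~\ref{def:normal} lies in
a polydisc of radius $O(M^{1/7})$. If $M_0$ is small, the Schwarz lemma
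shows that the ratios differ from $1$ by at most $\varepsilon$ there.

Finally, write a solution of the old chain in the new variables, and
let $t=\sup_j|x_j|<\infty$. The bound $2/9$ holds on the whole old
domain, and the new couplings are at most $1/2$ when $M_0$ is small.
Hence \eqref{eq:force} gives
\[
 \tfrac79\,t^7\le5\sum_{i=0}^6t^i+\tfrac{11}9D^7+t.
\]
For $t\ge8D$ the right side is at most
$(\frac57+2\cdot8^{-7}+8^{-6})\,t^7<\frac79t^7$. Thus $t<8D$.
\end{proof}

\section{Renormalization of normal families}\label{sec:renorm}

This section constructs the expanding step in
Proposition~\ref{prop:E} and the contracting step in
Proposition~\ref{prop:C}. Together they give
Theorem~\ref{thm:renorm}, which is proved at the end of the section.

\begin{Definition}[Renormalization]\label{def:renorm}
Let $h$ and $h'$ be $\varepsilon$-normal families with data $(a,b,d)$
and $(a',b',d')$. We call $h'$ a \emph{renormalization of $h$ of order
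$i\in\{1,2\}$} if there are a continuous map
$\Gamma:[-4,4]^7\to[-4,4]^7$ and a real number $r$,
$e^{-a}\le|r|\le1$, with the following property. For every
$c'\in[-4,4]^7$ and every solution $(s,x)$ of $h$ at the parameter
$\Gamma(c')$, the $i$-th derived word and the values $x_j/r$ at the
retained sites form a solution of $h'$ at $c'$, bounded by $8e^{d'}$.
We allow the order of the sites to be reversed, for all solutions at
once.
\end{Definition}

Let $\mathcal C$ be the cone of data satisfying
\begin{equation}\label{eq:cone}
 0.1\,a\le b\le0.13\,a,\qquad 0\le d\le0.012\,a.
\end{equation}

\begin{Theorem}[Renormalization theorem]\label{thm:renorm}
For every sufficiently small $\varepsilon$ there is $a_0$ such that
each $\varepsilon$-normal family with data in $\mathcal C$ and
$a\ge a_0$ has two $\varepsilon$-normal renormalizations with data in
$\mathcal C$. One satisfies $1.24\,a\le a'\le1.28\,a$, and the other
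satisfies $0.73\,a\le a'\le0.79\,a$.
\end{Theorem}

Throughout the section, $h$ is an $\varepsilon$-normal family with
\begin{equation}\label{eq:range}
 b\ge7d+a/100,\qquad d\le a/2.
\end{equation}
These inequalities hold on $\mathcal C$. We write $o(1)$ for a quantity
that tends to zero as $(\varepsilon,1/a)\to0$, uniformly in the family
and in all other variables. Constants in $O(\cdot)$ and $\asymp$ are
absolute. By \eqref{eq:range},
\begin{equation}\label{eq:weak}
 (J+K)D\le2e^{-a/100}=o(1).
\end{equation}
Thus \eqref{eq:force} shows that every solution satisfies
\begin{equation}\label{eq:apriori}
 f_{ST}(x_j)=o(1)\qquad\text{at each site of type }ST.
\end{equation}

Each step ends with an application of Lemma~\ref{lem:zoom} on a
polydisc of radius $r_0$. We write $Q\approx Z$ if
\[
 Q=\nu Z\bigl(1+O(r_0)+o(1)\bigr),
\]
where $\nu\asymp1$ is a positive constant that may depend on $D$. The
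constants are chosen in this order. First $r_0$ is fixed, so small
that the terms $O(r_0)$ are below $1/20$. Next $\varepsilon$ and $1/a$
are taken small enough to control the terms $o(1)$. Finally $a$ is
increased, in terms of $\varepsilon$, to meet the bound $M_0$ of
Lemma~\ref{lem:zoom}.

\subsection{The expanding step}

\begin{Proposition}\label{prop:E}
Assume \eqref{eq:range}. If $\varepsilon$ is small and
$a\ge a_0(\varepsilon)$, then $h$ has an $\varepsilon$-normal
renormalization of order one with
\begin{equation}\label{eq:E}
 a'=\tfrac87a+b+O(1),\qquad b'=\tfrac17a+\tfrac67d+O(1),\qquad
 d'=\tfrac17d+O(1).
\end{equation}
\end{Proposition}

\begin{proof}
\step{Step 1: Elimination.}
Let $H=h_A(x,v)+h_B(v,u)+h_A(u,y)$, and put $u=Dw$. For
$|x|,|y|,|c_i|\le1$ and $|v|,|w|\le2$, \eqref{eq:weak} gives
\[
 \partial_vH=P_c(v)-1+o(1),\qquad
 D^{-7}\partial_uH=D^{-7}P_c(Dw)+1+o(1).
\]
These models form a compact family, parametrized by $1/D\in[0,1]$. At
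$c=0$ they have the nondegenerate zero $(v,w)=(1,-1)$. Hence, for
$(x,y,c)$ in a fixed polydisc, $H$ has a unique critical point with
$(v,w)$ near $(1,-1)$. Let $\tilde h_A(x,y)$ be the critical value, and
let $\tilde h_B=h_A$. For $|c|=O(r_0)$ we have $v\approx1$ and
$-u\approx D$, and the Hessian determinant of $H$ in $(v,u)$ is
$\approx D^6$.

\step{Step 2: The new family.}
By \eqref{eq:elim}, $\tilde f_{AA}=f_{AA}+O(JD)=P_c+o(1)$ on the fixed
polydisc. Its Taylor coefficients of degree at most six form a vector
$\tilde c=c+o(1)$, which we take as the new parameter. On
$|x|,|y|,|\tilde c_i|<r_0$ we obtain a centered family with
\[
 \tilde\sN=1+o(1),\qquad \tilde\sJ_A\approx J^2K/D^6=\kappa J^2,\qquad
 \tilde\sJ_B\approx J.
\]
Moreover,
\[
 \tilde\sR=\partial_1h_A(x,v)-\partial_1h_A(x,0)\approx-J,\qquad
 \tilde\sL=\partial_2h_A(0,x)-\partial_2h_A(u,x)\approx-JD.
\]
Lemma~\ref{lem:zoom} applies with $m\asymp J$ and $M\asymp JD$, and
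\eqref{eq:newdata} becomes \eqref{eq:E}.

\step{Step 3: Location of the solutions.}
The real parameters of the rescaled family correspond to real
$c=o(1)$. This defines $\Gamma$. For such $c$, \eqref{eq:apriori} shows
that the sites of types $AA$, $AB$, $BA$ of any solution equal $o(1)$,
$1+o(1)$, $-D(1+o(1))$, respectively. The two interior sites of each
block $ABA$ are therefore the critical point of Step~1. The sites of
type $AA$ form a solution of $\tilde h$ in $(-r_0,r_0)$, and the last
assertion of Lemma~\ref{lem:zoom} completes the proof.
\end{proof}

\subsection{A model for two interacting sites}

For $g=(g_0,\dots,g_6)$, let
\[
 \Phi_g(\xi):=\sum_{i=0}^4g_i\xi^i+3\xi^5,\qquad
 \Psi_g(\eta):=g_5+g_6\eta+\eta^3.
\]
The equations $\Phi_g(\xi)=\eta$, $\Psi_g(\eta)=\xi$ describe a quintic
site and a cubic site joined by a bond of unit coupling. Set
$g_*=(0,1,0,-1,0,0,1)$, so that $\Phi_{g_*}=\xi-\xi^3+3\xi^5$ and
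$\Psi_{g_*}=\eta+\eta^3$. For $g$ near $g_*$, let $\Psi_g^{-1}$ be the
local inverse near zero.

\begin{Lemma}\label{lem:model}
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2em]
\item The only real solution of $\Phi_{g_*}(\xi)=\eta$,
$\Psi_{g_*}(\eta)=\xi$ is $(0,0)$.
\item One has $\Phi_{g_*}-\Psi_{g_*}^{-1}=12\xi^7+O(\xi^9)$. The map
sending $g$ to the Taylor coefficients of degree at most six of
$\Phi_g-\Psi_g^{-1}$ has invertible derivative at $g_*$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For real $\xi$, the number $t=1-\xi^2+3\xi^4$ is positive, so
$t^3\ge1+3(t-1)=1-3\xi^2+9\xi^4$. Since
\[
 \Psi_{g_*}(\Phi_{g_*}(\xi))-\xi=\xi^3(t^3-1+3\xi^2),
\]
the left side has modulus at least $9|\xi|^7$. This proves (i).

The inverse of $\eta+\eta^3$ is
$G(\xi)=\xi-\xi^3+3\xi^5-12\xi^7+O(\xi^9)$, which gives the expansion
in (ii). Use local coordinates $(\sigma,z)$ near $(1,0)$ defined by
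$g_6=\sigma^2$ and $g_5=-\sigma^3z$. Then
$\Psi_g^{-1}(\xi)=\sigma G(z+\sigma^{-3}\xi)$. Its coefficients of
degrees five and six are $\sigma^{-14}G^{(5)}(z)/5!$ and
$\sigma^{-17}G^{(6)}(z)/6!$. Their Jacobian matrix at $(1,0)$ is
$\operatorname{diag}(-42,-84)$. The parameters $g_0,\dots,g_4$
translate the five lower coefficients and do not affect these two.
\end{proof}

\subsection{The contracting step}

\begin{Proposition}\label{prop:C}
Assume \eqref{eq:cone}. If $\varepsilon$ is small and
$a\ge a_0(\varepsilon)$, then $h$ has an $\varepsilon$-normal
renormalization of order two with
\begin{equation}\label{eq:C}
\begin{gathered}
 a'=\tfrac{153}{245}a+\tfrac87b+\tfrac{104}{105}d+O(1),\\
 b'=\tfrac{18}{245}a+\tfrac17b+O(1),\qquad
 d'=\tfrac2{245}a-\tfrac1{105}d+O(1).
\end{gathered}
\end{equation}
\end{Proposition}

\begin{proof}
Put $p=15^{1/7}<3/2$, and define $c_*\in(-4,4)^7$ by
\[
 P_*(x):=P_{c_*}(x)=x^7-\tfrac73px^6+\tfrac75p^2x^5.
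\]
Then $P_*'(x)=7x^4(x-p)^2$ and $P_*(p)=p^7/15=1$. Thus $P_*$ is an
increasing homeomorphism of $\R$, and
\[
 P_*(x)=\alpha x^5+O(x^6),\qquad P_*(p+t)-1=\beta t^3+O(t^4),
 \qquad \alpha=\tfrac75p^2,\quad\beta=\tfrac73p^4.
\]
We work with $c$ near $c_*$.

\step{Step 1: Elimination of the sites of type $BA$.}
The polynomial $D^{-7}P_*(Dw)+1$ has a unique real zero $w_D$. It lies
in $[-1,-1/2]$, where the derivative is at least $7/64$. For
$|x|,|y|<2$ and $c$ in a fixed neighborhood of $c_*$, the function
$u\mapsto h_B(y,u)+h_A(u,x)$ therefore has a unique critical point
$u(y,x)$ with $u/D$ near $w_D$, as in the proof of
Proposition~\ref{prop:E}. Let $k(y,x)$ be the critical value. When
$c=c_*+o(1)$,
\begin{equation}\label{eq:k}
 u=Dw_D(1+o(1)),\qquad \sJ[k]\approx KJ/D^6=\kappa J.
\end{equation}
After each factor $BA$ is replaced by the bond $k$, the blocks
\eqref{eq:second} consist of the bonds
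\begin{equation}\label{eq:blocks}
 A'':\ h_A,\,k,\,h_A,\,h_A,\,k,\qquad\qquad B'':\ h_A,\,k.
\end{equation}

\step{Step 2: Splitting the zero of order seven.}
By \eqref{eq:elim} and \eqref{eq:weak},
\[
 \psi(y):=\partial_2h_A(0,y)+\partial_1k(y,0)=P_c(y)-1+o(1).
\]
Since $p$ is a simple zero of $P_*''$, the function $\psi''$ has a
unique zero $q=q(c)$ near $p$. Similarly,
\[
 \varphi(x):=\partial_2k(q,x)+\partial_1h_A(x,q)=P_c(x)+o(1).
\]
Let $\varphi_i$ be the Taylor coefficients of $\varphi$ at $0$, and
$\psi_i$ those of $\psi$ at $q$. The map
$c\mapsto(\varphi_0,\dots,\varphi_4,\psi_0,\psi_1)$ differs by $o(1)$
from the same map for $P_c$ and $P_c-1$. The latter vanishes at $c_*$.
Because $P_*'(p)=P_*''(p)=0$, its derivative there sends a polynomial of
degree at most six to its $4$-jet at $0$ and its $1$-jet at $p$. This
is an isomorphism. We can thus use
$(\varphi_0,\dots,\varphi_4,\psi_0,\psi_1)$ as parameters in a fixed
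neighborhood of zero.

Define $X,Y>0$ by $\alpha X^5=3JY$ and $\beta Y^3=JX$. Then
$X\asymp J^{2/7}$ and $Y\asymp J^{3/7}$. Let $g$ range over the unit
polydisc about $g_*$, and set
\[
 \varphi_i=JYX^{-i}g_i\quad(0\le i\le4),\qquad
 \psi_0=JXg_5,\qquad \psi_1=JXY^{-1}g_6.
\]
Then $\varphi_i=O(X^{5-i})$ and $\psi_i=O(Y^{3-i})$. In particular,
$c=c_*+o(1)$ and $q=p+o(1)$. Whenever $X\xi=o(1)$ and $Y\eta=o(1)$, we
have
\begin{equation}\label{eq:local}
 \frac{\varphi(X\xi)}{JY}=\Phi_g(\xi)+o(1)\,\xi^5,\qquad
 \frac{\psi(q+Y\eta)}{JX}=\Psi_g(\eta)+o(1)\,\eta^3.
\end{equation}

\step{Step 3: Elimination inside the long block.}
Introduce the scales
\[
 X_1=J^{1/5},\qquad X_2=(JD)^{1/5},\qquad Y_3=(JX_2)^{1/3}.
\]
They tend to zero, and so do $X/X_1$, $X/X_2$, and $Y/Y_3$. Consider
the last four bonds of $A''$,
\[
 H=k(y,x_1)+h_A(x_1,x_2)+h_A(x_2,y_3)+k(y_3,x).
\]
Write $x_1=X_1z_1$, $x_2=X_2z_2$, and $y_3=q+Y_3z_3$. Suppose that $z$
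is bounded, $x=O(X_2)$, and $y-q=O(Y_3)$. We compare each derivative of
$H$ with $\varphi$ or $\psi$ by integrating the couplings. Using
$\partial_2k(q,x_2)=\partial_2h_A(u(q,x_2),x_2)$ in the second line, we
get
\begin{align*}
 \partial_{x_1}H&=\varphi(x_1)-J(x_2-q)(1+o(1))+O(\kappa JY_3),\\
 \partial_{x_2}H&=\varphi(x_2)-J\bigl(x_1-u(q,x_2)\bigr)(1+o(1))+O(JY_3),\\
 \partial_{y_3}H&=\psi(y_3)-Jx_2(1+o(1))+O(\kappa JX_2).
\end{align*}
Divide these expressions by $X_1^5$, $X_2^5$, and $Y_3^3$. By
\eqref{eq:k} and \eqref{eq:local}, the result is
\begin{equation}\label{eq:triangular}
 \bigl(\alpha z_1^5+p,\ \ \alpha z_2^5+w_D,\ \ \beta z_3^3-z_2\bigr)+o(1).
\end{equation}
This model has exactly one real zero. It is nondegenerate and has
$z_1<0<z_2,z_3$. For $|x|<X$ and $|y-q|<Y$, let $\ell(y,x)$ be the value
of $H$ at the corresponding critical point. There
\[
 -x_1\approx X_1,\qquad x_2\approx X_2,\qquad y_3-q\approx Y_3,
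\]
and the Hessian determinant is $\approx X_1^4X_2^4Y_3^2$. Set
\begin{equation}\label{eq:small}
\begin{gathered}
 \kappa_1:=\frac{\kappa^2J^3}{X_1^4X_2^4Y_3^2}=\kappa^2J^{3/5}D^{-14/15},\\
 \rho:=\frac{\kappa X_1}{X}\asymp\kappa J^{-3/35},\qquad
 \lambda:=\frac{\kappa Y_3}{Y}\asymp\kappa J^{-1/35}D^{1/15}.
\end{gathered}
\end{equation}
By \eqref{eq:elim} and \eqref{eq:k}, for every $|\bar y-q|<Y$,
\begin{equation}\label{eq:ell}
\begin{aligned}
 \sJ[\ell]&\approx\kappa_1J,\\
 \partial_1\ell(y,x)-\partial_1k(y,x)
   &=\partial_1k(y,x_1)-\partial_1k(y,x)\approx\rho JX,\\
 \partial_2k(\bar y,x)-\partial_2\ell(y,x)
   &=\partial_2k(\bar y,x)-\partial_2k(y_3,x)\approx\lambda JY.
\end{aligned}
\end{equation}
On the cone \eqref{eq:cone} we have $b-\frac3{35}a-\frac15d\ge0.01\,a$
and $\frac2{35}a-\frac1{15}d\ge0.05\,a$. Consequently, as $a\to\infty$,
\begin{equation}\label{eq:order}
 \rho\le\kappa X_2/X\to0,\qquad \lambda/\rho\to0,\qquad
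 \kappa_1\le\kappa\le\lambda.
\end{equation}

\step{Step 4: Fusion of the quintic and cubic sites.}
Put $x=X\xi$, $x'=X\xi'$, and $y=q+Y\eta$. The actions of the blocks
$A''$ and $B''$, divided by $JXY$, are now
\[
 H_A=\frac{h_A(x,y)+\ell(y,x')}{JXY},\qquad
 H_B=\frac{h_A(x,y)+k(y,x')}{JXY}.
\]
For $|\xi|,|\xi'|,|\eta|<1$, \eqref{eq:local} and \eqref{eq:ell} give
\[
 \partial_\eta H_B=\Psi_g(\eta)-\xi+o(1),\qquad
 \partial_\eta H_A-\partial_\eta H_B\approx\rho.
\]
For $(\xi,\xi',g)$ in a fixed neighborhood of $(0,0,g_*)$, each $H_S$
therefore has a unique critical point
$\eta_S=\Psi_g^{-1}(\xi)+o(1)$ near zero. Let $\tilde h_S(\xi,\xi')$ be
the critical value. Using \eqref{eq:elim}, and the last line of
\eqref{eq:ell} with $\bar y=q$, we find
\[
 \tilde f_{AA}(\xi)
 =\frac{\varphi(X\xi)}{JY}-\eta_A(\xi,0)(1+o(1))+O(\lambda)
 =\Phi_g(\xi)-\Psi_g^{-1}(\xi)+o(1).
\]
By Lemma~\ref{lem:model}(ii), the Taylor coefficients $\tilde c$ of
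degree at most six of $\tilde f_{AA}$ can be used as parameters in place
of $g$. We obtain a centered family on
$|\xi|,|\xi'|,|\tilde c_i|<r_0$, with $g=g_*+O(r_0)+o(1)$ and
$\tilde\sN=12+O(r_0)+o(1)$.

On this domain, $\partial_\eta^2H_S=1+O(r_0)+o(1)$ along the segment
from $\eta_A$ to $\eta_B$. Hence $\eta_B-\eta_A\approx\rho$. Formulas
\eqref{eq:elim}, \eqref{eq:k}, and \eqref{eq:ell} now yield
\[
 \tilde\sJ_A\approx\kappa_1,\qquad \tilde\sJ_B\approx\kappa,\qquad
 \tilde\sR=(\eta_B-\eta_A)(1+o(1))\approx\rho,\qquad
 \tilde\sL\approx\lambda.
\]
By \eqref{eq:order}, Lemma~\ref{lem:zoom} applies with $m\asymp\lambda$
and $M\asymp\rho$. It gives
\[
 e^{-a'}\asymp\kappa_1\lambda^{-6/7},\qquad
 e^{-b'}\asymp\kappa\rho^{-6/7},\qquad e^{7d'}\asymp\rho/\lambda.
\]
Substituting \eqref{eq:small} proves \eqref{eq:C}. The total rescaling
factor of the sites has modulus $\asymp X\lambda^{1/7}$, which lies in
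$[e^{-a},1]$.

\step{Step 5: Location of the solutions.}
The real parameters of the rescaled family correspond to real
$g=g_*+o(1)$ and $c=c_*+o(1)$. This defines $\Gamma$. Take any solution
of $h$ at such a parameter. We must show that its eliminated sites are
the critical points used above.

Since $P_*$ is a homeomorphism of $\R$, \eqref{eq:apriori} shows that
the sites of types $AA$, $AB$, $BA$ equal $o(1)$, $p+o(1)$,
$D(w_D+o(1))$, respectively. Thus the sites of type $BA$ are the
critical points of Step~1, and the other sites are stationary for the
bonds \eqref{eq:blocks}. At every site $x$ of type $AA$, the equation
gives $\varphi(x)=O(JD)$, so $x=O(X_2)$ by \eqref{eq:local}. At every
site $y$ of type $AB$ it then gives $\psi(y)=O(JX_2)$, so
$y-q=O(Y_3)$. Hence \eqref{eq:triangular} applies in each block $A''$,
and $(z_1,z_2,z_3)$ lies within $o(1)$ of the real zero of the model.

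Now let $x=X\xi$ be a retained site, and let $y=q+Y\eta$ be the site
following it. The bonds entering $x$ and leaving $y$ are both $k$. By
\eqref{eq:local} and the bounds just obtained on the outer neighbors,
the equations at these two sites are
\begin{align*}
 \Phi_g(\xi)+o(1)\,\xi^5&=\eta\,(1+o(1))+O(\lambda),\\
 \Psi_g(\eta)+o(1)\,\eta^3&=\xi\,(1+o(1))+O(\kappa X_2/X).
\end{align*}
The last terms are $o(1)$ by \eqref{eq:order}. Thus
$|\xi|^5=O(1+|\eta|)$ and $|\eta|^3=O(1+|\xi|)$, so $\xi$ and $\eta$
are bounded. Lemma~\ref{lem:model}(i) and compactness then give
$\xi,\eta=o(1)$.

All sites therefore lie in the neighborhoods where the critical points
of Steps~3 and~4 are unique. The retained sites form a solution of
$\tilde h$ in $(-r_0,r_0)$, and Lemma~\ref{lem:zoom} completes the
proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:renorm}]
Insert \eqref{eq:cone} into \eqref{eq:E}. For large $a$ we get
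\[
 1.24\le a'/a\le1.28,\qquad 0.14\le b'/a\le0.16,\qquad d'/a\le0.002.
\]
In the same way, \eqref{eq:C} gives
\[
 0.73\le a'/a\le0.79,\qquad 0.087\le b'/a\le0.093,\qquad d'/a\le0.0085.
\]
In both cases $0.1\le b'/a'\le0.13$ and $d'/a'\le0.012$. The inequality
$d'\ge0$ is part of normality.
\end{proof}

\section{Construction of the potential}\label{sec:potential}

We now produce a normal family from the action \eqref{eq:action} and
renormalize it infinitely many times. Fix $\varepsilon$ and $a_0$ for
which Proposition~\ref{prop:E} and Theorem~\ref{thm:renorm} hold.
By \eqref{eq:weak}, we may also assume that $(J+K)D\le1/100$ whenever
$a\ge a_0$ and \eqref{eq:range} holds.

\begin{Proposition}\label{prop:tower}
Let $W:\T\to\R$ be real analytic. There are a real trigonometric
polynomial $U$ of degree at most four, $\varepsilon$-normal families
$h^{(n)}$, and parameters $c^{(n)}\in[-4,4]^7$, $n\ge0$, with the
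following properties.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2em]
\item The data $(a_n,b_n,d_n)$ are bounded, and satisfy
\eqref{eq:range} and $a_n\ge a_0$.
\item Each $h^{(n+1)}$ is a renormalization of $h^{(n)}$ given by
Proposition~\ref{prop:E} or~\ref{prop:C}, and its parameter map sends
$c^{(n+1)}$ to $c^{(n)}$.
\item For $V=W+U$, each configuration \eqref{eq:hull} has the form
$x_j=m_j+t_j$, with $m_j\in\Z$, $|t_j|<1/4$, and
$m_{j+1}-m_j\in\{0,1\}$. Write $A$ for a step $1$ and $B$ for a step
$0$. After a fixed rescaling and possibly a reversal, this word and
$(t_j)$ form a solution of $h^{(0)}$ at $c^{(0)}$, bounded by
$8e^{d_0}$. For a suitable origin of the phase,
\begin{equation}\label{eq:coding}
 m_j\le\theta+j\omega\le m_j+1\qquad(j\in\Z).
\end{equation}
\end{enumerate}
\end{Proposition}

\begin{proof}
\step{Step 1: The initial family.}
The trigonometric polynomials $U$ of degree at most four and mean zero
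form a space of dimension eight. The $7$-jet of $U'$ at zero is a linear
coordinate system on this space, because a nonzero trigonometric
polynomial of degree at most four cannot vanish to order nine. For
$\Lambda\ge1$ and $c\in\mathbb C^7$, let $U$ be the element for which
$V=W+U$ satisfies
\[
 2t+V'(t)=\Lambda P_c(t)+O(t^8)\qquad(t\to0).
\]
Up to an additive constant,
\begin{equation}\label{eq:well}
 \Lambda^{-1}V(t)=\frac{\sin^8(\pi t)}{8\pi^8}+O(|c|+\Lambda^{-1}),
\end{equation}
uniformly on a complex strip. Here and in the rest of the paper,
constants may depend on $W$. With $n_A=1$ and $n_B=0$, put
\[
 h_S(t,t')=\Lambda^{-1}\Bigl(\tfrac12(t'-t+n_S)^2+V(t)\Bigr).
\]
Then $f_{ST}(t)=\Lambda^{-1}(2t+V'(t)+n_S-n_T)$. This family is
centered, and
\[
 \sJ_A=\sJ_B=\Lambda^{-1},\qquad \sR=\sL=-\Lambda^{-1},\qquad
 \sN=1+O(|t|),
\]
uniformly for $\Lambda\ge1$ and $|c_i|\le1$. Fix $r_0<1/4$ such that
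$|\sN-1|\le1/10$ for $|t|<r_0$. For large $\Lambda$,
Lemma~\ref{lem:zoom} gives an $\varepsilon$-normal family $h^{(0)}$ with
data $\frac17(\log\Lambda)(1,1,0)+O(1)$. Its parameters correspond to
$c=O(\Lambda^{-1/7})$.

\step{Step 2: Minimizers are solutions.}
Let $c=O(\Lambda^{-1/7})$ be real. Suppose that a term $x_j$ of a
configuration \eqref{eq:hull} has distance at least $r_0$ from $\Z$.
Moving it to the nearest integer changes the two adjacent quadratic
terms by $O(1)$. By \eqref{eq:well}, it lowers $V(x_j)$ by a fixed
positive multiple of $\Lambda$ when $\Lambda$ is large. This contradicts
minimality. Thus $x_j=m_j+t_j$ with $|t_j|<r_0$.

Translate the phase so that $\sup\{\theta:\chi(\theta)<-1/2\}=0$.
Monotonicity of $\chi$ gives \eqref{eq:coding}. Hence
$|m_{j+i}-m_j-i\omega|\le1$ for all $i\ge1$. For $i=1$ this shows that
the steps are $0$ or $1$. Dividing by $1-\omega=1/(1+\tau)$ shows that
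the word is silver. Stationarity of \eqref{eq:action} is exactly
\eqref{eq:chain}, so (iii) follows from Lemma~\ref{lem:zoom}, for every
real parameter of $h^{(0)}$.

\step{Step 3: Iteration and choice of the parameter.}
Apply Proposition~\ref{prop:E} twice. For large $\Lambda$ this is
allowed, and the data become, in turn,
\[
 \tfrac1{49}(\log\Lambda)(15,1,0)+O(1),\qquad
 \tfrac1{343}(\log\Lambda)(127,15,0)+O(1).
\]
Since $0.1<15/127<0.13$, we can fix $\Lambda$ so large that the data of
$h^{(2)}$ lie in $\mathcal C$ and their first entry $a_*$ is at least
twice the threshold of Theorem~\ref{thm:renorm}. For $n\ge2$, use the
contracting step if $a_n\ge a_*$, and the expanding step otherwise. By
Theorem~\ref{thm:renorm} and induction, the data stay in $\mathcal C$
and
\[
 0.73\,a_*\le a_n\le1.28\,a_*.
\]
The construction thus continues indefinitely, and (i) holds. The
parameter maps $\Gamma_n$ are continuous maps of the compact cube
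$[-4,4]^7$ into itself. Their inverse limit is nonempty, so there is a
sequence with $c^{(n)}=\Gamma_n(c^{(n+1)})$ for all $n$. The parameter
$c^{(0)}$ determines $U$.
\end{proof}

\section{Geometry of the cantorus}\label{sec:geometry}

We keep the objects of Proposition~\ref{prop:tower}. Each configuration
\eqref{eq:hull} induces, for every $n$, a solution of $h^{(n)}$ at
$c^{(n)}$ that is bounded by $8e^{d_n}$. We call it the \emph{solution
of level $n$}. Its bonds correspond to integer intervals of the
original configuration, and the letter of a bond determines the
original word on that interval. At each renormalization the new $A$
contains at least two old letters $A$, and the new $B$ contains at
least one. Therefore
\begin{equation}\label{eq:length}
 \text{every bond of level $n$ has length at least }2^{n-1}.
\end{equation}

Since the data are bounded, the couplings and the rescaling factors are
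bounded above and away from zero, uniformly in $n$. By Cauchy's
estimates, the derivatives of the left side of \eqref{eq:chain} are
also uniformly bounded on $[-8e^{d_n},8e^{d_n}]^3$. We deduce both
parts of Theorem~\ref{thm:B} from these uniform bounds.

\subsection{Separation of minimizing orbits}

Call two configurations \eqref{eq:hull} \emph{$(n,\delta)$-close} if
their bonds of level $n$ containing $[-1,0]$ are the same interval and
carry the same letter, and the values of their solutions of level $n$
differ by at most $\delta$ at each end of this bond.

\begin{Lemma}\label{lem:close}
There is $C_1>2$, independent of $n$, such that $(n,\delta)$-close
configurations are $(n+1,C_1\delta)$-close whenever $C_1\delta\le1$.
\end{Lemma}

\begin{proof}
Let $(s,x)$ and $(\bar s,\bar x)$ be two solutions of level $n$. Suppose
that $s_{j-1}=\bar s_{j-1}$, and that their values at $j-1$ and $j$
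differ by at most $\delta$. Subtracting the equations at the site $j$
gives
\[
 \bigl|\partial_1h^{(n)}_{s_j}(x_j,x_{j+1})
      -\partial_1h^{(n)}_{\bar s_j}(x_j,\bar x_{j+1})\bigr|\le C\delta.
\]
If $s_j\ne\bar s_j$, the left side is at least
$|\sR(x_j)|-9(J+K)D\ge1/2$. So $s_j=\bar s_j$ when $\delta$ is small.
The lower bound on the couplings then gives
$|x_{j+1}-\bar x_{j+1}|\le C'\delta$. The same argument, with $\sL$ in
place of $\sR$, works to the left.

Repeat this nine times in each direction. The letters agree on all these
bonds, and the sites differ by $O(\delta)$. Retained sites are
recognized from at most two letters on each side, and consecutive ones
are at most seven bonds apart. Hence the two configurations have the
same bond of level $n+1$ over $[-1,0]$, with the same letter. The bound
on the rescaling factor completes the proof.
\end{proof}

\subsection{Growth of Jacobi fields}

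A \emph{Jacobi field} along a solution is a sequence $(v_j)$ satisfying
the linearization of \eqref{eq:chain}. Its \emph{size} on the bond
between $j$ and $j+1$ is $|v_j|+|v_{j+1}|$.

\begin{Lemma}\label{lem:jacobi}
A Jacobi field of level $n$, restricted to the retained sites and
rescaled, is a Jacobi field of level $n+1$. There is $C_2>1$,
independent of $n$, such that the following sizes agree up to a factor
$C_2$: those on two adjacent bonds of level $n$, and those on a bond of
level $n$ and on the bond of level $n+1$ containing it.
\end{Lemma}

\begin{proof}
The linearized equation is a three-term recurrence with bounded
coefficients, whose outer coefficients are bounded away from zero. This
compares adjacent bonds. Since a new bond consists of at most seven old
ones, it also bounds the size at level $n+1$ by a multiple of the size
at level $n$.

The eliminated sites are nondegenerate critical points. The entries of
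the field at these sites are thus obtained from its entries at the two
ends of the block, by the derivatives of the implicit functions of
Section~\ref{sec:renorm}. The chain rule and \eqref{eq:elim} give the
first assertion. In the rescaled variables of that section, the
implicit functions are bounded and holomorphic on fixed neighborhoods
of the points where they are evaluated. All the scales are bounded
above and away from zero, because the data are bounded. Cauchy's
estimates therefore give the remaining inequality.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:A} and~\ref{thm:B}]
Take $U$ from Proposition~\ref{prop:tower}. The projection of
$\M_\omega$ omits $1/2$, so $\M_\omega$ is a cantorus.

Let $z,\bar z\in\M_\omega$ be at a small distance $\delta>0$, and choose
their configurations so that $x_0$ and $\bar x_0$ are close. By
Proposition~\ref{prop:tower}(iii), they have the same integers
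$m_{-1},m_0$, and they are $(0,C\delta)$-close. Let $n$ be the largest
integer with $C_1^nC\delta\le1$. By Lemma~\ref{lem:close} they share a
bond of level $n$ over $[-1,0]$. By \eqref{eq:length}, $m_j=\bar m_j$
for at least $2^{n-1}$ consecutive values of $j$.

Suppose that their phases satisfy $\theta<\bar\theta$. By
\eqref{eq:coding}, none of the corresponding points $j\omega$ lies in
the interval $(-\bar\theta,-\theta)$ modulo one. Since $\omega$ has
bounded partial quotients, any $N$ consecutive multiples of $\omega$ are
$O(1/N)$-dense in $\T$. Hence
\[
 |\theta-\bar\theta|=O(2^{-n})=O(\delta^\gamma),\qquad
 \gamma:=\frac{\log2}{\log C_1}.
\]
Thus $\vartheta$ is $\gamma$-H\"older. Since it maps $\M_\omega$ onto
$\T$, we have $1\le\gamma^{-1}\dim_H\M_\omega$. This proves (i).

Tangent orbits of $F_V$ have the form $(v_j,v_j-v_{j-1})$, where $(v_j)$
is a Jacobi field. Given $j\ne0$, let $n$ be the least integer with
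$2^{n-1}\ge|j|$. By \eqref{eq:length}, the intervals $[-1,0]$ and
$[j-1,j]$ lie in equal or adjacent bonds of level $n$. By
Lemma~\ref{lem:jacobi}, the sizes of the field on these two intervals
agree up to a factor $C_2^{2n+1}$. Since $n\le\log_2|j|+2$, this proves
(ii). Theorem~\ref{thm:A} follows by taking $W=0$.
\end{proof}

\begin{Remark}\label{rem:final}
By \eqref{eq:well}, $2+V''$ is negative somewhere when $\Lambda$ is
large. An essential invariant circle of \eqref{eq:map} would induce an
increasing lift $G$ with $G+G^{-1}=2\,\mathrm{Id}+V'$
\cite{Mat84}. Our maps therefore have no such circle.
The exponent $\gamma$ obtained here is small and is not computed. The
proof does not decide whether fewer than four harmonics suffice, or
whether a cantorus of an analytic twist map can have a projection of
positive length.
\end{Remark}

\end{document}
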